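\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ovl}{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
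\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Algebraic hyperbolic Bishop surfaces]{Real algebraic hyperbolic Bishop surfaces biholomorphic to their normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the real algebraic surfaces of $\C^2$ that are biholomorphic to their Moser--Webster normal form at a non-exceptional hyperbolic complex tangent, when this normal form is not a quadric. They are the surfaces algebraically equivalent to one of the form $w=|z|^2+a(w)(z^2+\ovl z^2)+b(w)|z|^4$, $\Im(w)=0$. Up to an algebraic biholomorphism, the normalizing map is then given by a Jacobi elliptic function, whose nome yields a complete invariant of algebraic equivalence. The proof rests on a general result: an algebraic, possibly multivalued, twist map that is analytically integrable is algebraically integrable.
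\end{abstract}

\maketitle

\section{Introduction}
Two germs of real algebraic submanifolds of $\C^n$ are \emph{formally}, \emph{biholomorphically} or \emph{algebraically equivalent} if one is mapped onto the other by an invertible map whose components are formal, convergent or algebraic power series. (A germ of real analytic manifold is called algebraic if it lies in a real algebraic set of the same dimension.) S. M. Webster proved that biholomorphisms between Levi non-degenerate algebraic hypersurfaces are algebraic \cite{We1}, and M. S. Baouendi, P. Ebenfelt and L. P. Rothschild asked whether the last two notions of equivalence always agree \cite{BER}. They do for hypersurfaces \cite{BMR} and for CR manifolds whose CR orbits have constant dimension \cite{Mir}. G. Rond \cite{Ro} showed that they do not in general, by means of a surface with a complex tangent.

In this paper a \emph{Bishop surface} is a germ at $0\in\C^2$ of a real analytic surface
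$$w=z\ovl z+\g(z^2+\ovl z^2)+O(|z|^3),\qquad 0<\g<\infty$$
(see \cite{Bi}). It is \emph{elliptic} if $\g<\frac12$ and \emph{hyperbolic} if $\g>\frac12$. The invariant $\g$ is \emph{non-exceptional} if the roots of $\g X^2-X+\g$ are not roots of unity. For such a $\g$, J. K. Moser and S. M. Webster \cite{MW} proved that the surface is formally equivalent to a unique normal form
$$N_{\g,\e,s}:\qquad w=z\ovl z+(\g+\e w^s)(z^2+\ovl z^2),\quad \Im(w)=0,$$
where either $\e=\pm1$ and $s\geq1$, or $\e=0$. In the elliptic case the normalization converges. Rond's example is the surface $w=|z|^2+\g(\ovl z^2+z^3\ovl z)$ with $\g<\frac12$ transcendental: no algebraic biholomorphism sends it into a real hyperplane.

In the hyperbolic case the normalization may diverge. Moser and Webster showed this for the surface with the same equation, and X. Gong for generic real analytic surfaces contained in $\{\Im(w)=0\}$ \cite{Go2}. When $\e=0$ convergence is a small divisor problem, and it holds under a Diophantine condition on $\g$ \cite{Go1} (see also \cite{Ch}). When $\e\neq0$, L. Stolovitch and Z. Zhao proved that a large part of the geometry of the normal form persists \cite{SZ}. We refer to \cite{GS} for a survey.

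Here we solve the convergence problem for all algebraic hyperbolic surfaces with $\e\neq0$, and we describe exactly the gap between biholomorphic and algebraic equivalence for those whose normalization converges. Call \emph{Euler surface} a germ
$$\cE_{a,b}:\qquad w=z\ovl z+a(w)(z^2+\ovl z^2)+b(w)z^2\ovl z^2,\quad \Im(w)=0,$$
where $a$ and $b$ are real algebraic power series and $a(0)=\g$. For fixed $w$ this is the biquadratic relation of Euler's addition theorem for elliptic integrals.

\begin{thm}\label{main}
Let $M$ be a real algebraic Bishop surface with non-exceptional invariant $\g>\frac12$ and normal form $N=N_{\g,\e,s}$, $\e\neq0$. Then $M$ is biholomorphically equivalent to $N$ if and only if $M$ is algebraically equivalent to an Euler surface.

In this case every biholomorphism from $N$ onto $M$ is a map of the form
$$(z,w)\longmapsto\Big(r(w)\,z\prod_{n\geq1}\Big((1-q^n)^2+\frac{q^nz^2}{t}\Big)^{(-1)^n},\ \varphi(w)\Big)$$
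followed by an algebraic biholomorphism. Here $q,r,\varphi\in\R\{w\}$, $q(0)=0$, and $t=w/(4\Gamma-\Gamma^{-1})$ with $\Gamma=\g+\e w^s$.
\end{thm}

In particular, if the normalization of $M$ converges, then $M$ is sent into a real hyperplane by an \emph{algebraic} biholomorphism, contrary to what happens in Rond's example. Together with \cite{Go1}, Theorem \ref{main} settles the convergence problem for all algebraic surfaces, for almost every $\g>\frac12$. Neither $\g>\frac12$ nor $\e\neq0$ can be dropped (Remark \ref{sharp}).

The product above is a Jacobi elliptic function with nome $q$. We will see that every Euler surface with $\e\neq0$ is the image of its normal form by such a map, for a well defined series $q$ that we call its \emph{nome}. The nome of $N$ itself is $0$. The next result completes the algebraic classification of the algebraic surfaces biholomorphic to $N$.

\begin{thm}\label{classif}
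Let $\g$ be non-exceptional, elliptic or hyperbolic, and let $\e\neq0$. Two Euler surfaces with normal form $N_{\g,\e,s}$ and nomes $q$, $q'$ are algebraically equivalent if and only if $q^m=q'^{\,n}$ for some integers $m,n\geq1$. In particular the surfaces
$$w=z\ovl z+(\g+\e w^s)(z^2+\ovl z^2)+w^sp(w)z^2\ovl z^2,\quad \Im(w)=0,$$
where $p\in\R[w]$ and $p(0)=1$, are all biholomorphically equivalent to $N_{\g,\e,s}$, and no two of them are algebraically equivalent.
\end{thm}

So the question of \cite{BER} has a negative answer for every non-exceptional $\g$, and already for surfaces defined over $\Q$. The criterion of Theorem \ref{main} can be checked on explicit equations:

\begin{thm}\label{poly}
Let $P=z\ovl z+\g(z^2+\ovl z^2)+O(|z|^3)$ be a polynomial of degree $d$ in which $\ovl z^d$ has a nonzero coefficient. Assume that $\g$ is non-exceptional and that $M=\{w=P(z,\ovl z)\}$ has $\e\neq0$. Then $M$ is not algebraically equivalent to an Euler surface. Hence, if $\g>\frac12$, every formal equivalence of $M$ with its normal form diverges.
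\end{thm}

For each non-exceptional $\g$ and each $d\geq4$, this applies to a Zariski dense open set of polynomials, and also of real valued polynomials (Remark \ref{generic}).

Theorem \ref{main} comes from a statement in dynamics. Let $\cA\subset\C^*$ be an open annulus centered at $0$, let $J$ be an open arc of the unit circle, and let
$$T(u,\la)=(\la u,\la)$$
be the integrable twist map. It acts on the field of germs of meromorphic functions along the subset $\cA\times J$ of $\C^2$.

\begin{thm}\label{twist}
Let $f_1$, $f_2$ be meromorphic near $\cA\times J$, with $df_1\wedge df_2\not\equiv0$. Assume that $f_1\circ T$ and $f_2\circ T$ are algebraic over $\C(f_1,f_2)$. Then the field generated by the $f_i\circ T^n$, $n\in\Z$, is algebraic over a subfield $E$ that is finitely generated over $\C$, is stable under $T$ and $T^{-1}$, and contains a non-constant function of $\la$ alone.
\end{thm}

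In other words, a branch of an algebraic correspondence that is analytically conjugate to $T$ becomes, after an algebraic change of variables, a birational map of a surface with a rational first integral. No invariant area form is assumed.

It is classical that an integrable twist map has curves of periodic points, and that these curves are algebraic when the map is. This is the source of the divergence results in \cite{Mo} and \cite[\S6]{MW}, where the map is a polynomial automorphism. For a general algebraic surface the map is multivalued, and the number of branches of its iterates may grow exponentially. We control this with a theorem of Z. Chatzidakis and E. Hrushovski \cite{CH}, a version for fields of G. Willis' theory of tidy subgroups \cite{Wi}. We also use an affine structure on the curves of periodic points. It is close to the connections of \cite{ABT}, and germs of maps along such curves were studied in \cite{Vo}. The link between pairs of involutions, biquadratic curves and elliptic functions is classical too; see \cite{We2,Du}.

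\section{Difference fields and meromorphic functions}
This section gathers the tools needed for Theorem \ref{twist}. If $\si$ is an automorphism of a field $\Omega$, we write $\Omega^\si$ for its fixed field.

\begin{thm}[{\cite[Theorem 1.8]{CH}}]\label{tidy}
Let $\si$ be a $\C$-automorphism of a field $\Omega\supset\C$, and let $f$ be a finite tuple in $\Omega$ such that $\si f$ is algebraic over $\C(f)$. There is a finite tuple $c$ in $\C(f,\si f,\si^2f,\ldots)$ such that $f$ is algebraic over $\C(c)$ and
\begin{equation}\label{convex}
c\in\C(\si^{-i}c,\si^jc)\qquad\text{for all } i,j\geq1.
\end{equation}
\end{thm}

\begin{rem}\label{disjoint}
If $L\subset\Omega$ is a subfield with $\si L=L$, then $L$ and $\Omega^\si$ are linearly disjoint over $L^\si$. Otherwise take a shortest relation $\sum a_if_i=0$, with $a_i\in\Omega^\si$ independent over $L^\si$, $f_i\in L$ and $f_1=1$. Applying $\si-1$ shows that all the $f_i$ are in $L^\si$, which is absurd.
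\end{rem}

\begin{rem}\label{etale}
The ring of algebraic power series is the Henselization of the polynomial ring at the origin. So finitely many algebraic power series in two variables are always regular functions on some smooth affine surface, \'etale over $\C^2$, expanded at a point above $0$ (see \cite{Ray}).
\end{rem}

\begin{rem}\label{hartogs}
Let $f$ be meromorphic on $\{r_1<|u|<R_1\}\times\Delta$, where $\Delta$ is a disc. Let $R(\la)$ be the supremum of the $R$ such that $f$ extends meromorphically to a neighborhood of $\{r_1<|u|<R\}\times\{\la\}$. Then $-\log R(\la)$ is subharmonic or identically $-\infty$. Indeed, the analogue for holomorphic functions is Hartogs' theorem, and a meromorphic function on a domain of $\C^2$ is a quotient of two holomorphic functions \cite{KS}. Since an arc is not thin at any of its points \cite[Theorem 3.8.3]{Ran}, a lower bound for $R(\la)$ on an arc deprived of one point also holds at that point.
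\end{rem}

We set $S(x,y)=(x+y,y)$. The next lemma says that a conjugacy with $S$ propagates along the curve of fixed points.

\begin{lem}\label{propagation}
Let $U\subset\C$ be a disc and let
\begin{equation}\label{adapted}
g(x,y)=\big(x+y+O(y^2),\ y+O(y^3)\big)
\end{equation}
be holomorphic near $U\times\{0\}$. Let $H=(x+O(y),O(y))$ be a holomorphic germ at a point of $U\times\{0\}$ with $g\circ H=H\circ S$. Then $H$ extends to a local biholomorphism near $U\times\{0\}$.
\end{lem}

\begin{proof}
The first component of the equation gives $H=(x+O(y),y+O(y^2))$, so any extension is a local biholomorphism along $y=0$. By the monodromy theorem it is enough to prove the following: if $H$ is holomorphic near $U'\times\{0\}$ for a disc $U'\Subset U$, then it extends near each point of $\partial U'\times\{0\}$. After a change $(x,y)\mapsto(\alpha x+\beta,\alpha y)$, we may assume that $U'$ is the unit disc and that the point is $(1,0)$.

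Fix $0<\delta<\frac18$ with $\{|x|\leq1+3\delta\}\subset U$. Set $x_1=1-\delta$ and let $0<\delta'<\delta$. For small $\rho$, the map $H$ is holomorphic near $\{|x|\leq x_1+\delta',\ |y|\leq\rho\}$. Let $|y|=\rho$, $|\arg y|\leq\frac14$ and $m=\lfloor3\delta/\rho\rfloor$. Then $|my-3\delta|<\delta$, so $|x-my|<x_1$ whenever $|x-x_1|\leq2\delta$. By \eqref{adapted} and induction on $j\leq m$,
$$g^j\big(H(x-my,y)\big)=\big(x-(m-j)y+O(\rho),\ y+O(\rho^2)\big)$$
uniformly, if $\rho$ is small enough. Hence $g^m\circ H\circ S^{-m}(\cdot,y)$ is holomorphic on $|x-x_1|<2\delta$, with a bound independent of $y$. It equals $H(\cdot,y)$ on $|x-x_1|<\delta'$.

Write $H=\sum h_n(y)(x-x_1)^n$. Cauchy's estimates give $|h_n|\leq C\delta'^{-n}$ on the circle $|y|=\rho$, and $|h_n|\leq C(2\delta)^{-n}$ on its arc $|\arg y|\leq\frac14$. By the two constants theorem there is an absolute constant $\vartheta>0$ such that
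$$|h_n(y)|\leq C\big((2\delta)^{\vartheta}\delta'^{\,1-\vartheta}\big)^{-n}\qquad\text{for }|y|\leq\rho/2.$$
If $\delta'$ was chosen close enough to $\delta$, then $(2\delta)^{\vartheta}\delta'^{\,1-\vartheta}>\delta$, and the series converges near $(1,0)$.
\end{proof}

\section{Algebraic twist maps}
In this section we prove Theorem \ref{twist}. We write $\si f=f\circ T$. A germ fixed by a power $\si^n$, $n\geq1$, is constant on the circles that $T$ rotates by an irrational angle, so it depends only on $\la$.

Let $c=(c_1,\ldots,c_l)$ be given by Theorem \ref{tidy} applied to $(f_1,f_2)$. Set $F=\C(c)$, and let $E$ be the field generated by the $\si^nF$, $n\in\Z$. It is algebraic over $F$ and has transcendence degree $2$. We may assume that $dc_1\wedge dc_2\not\equiv0$. We will show that $E$ has the required properties, by extending $c$ to a family of compact curves.

Fix a compact arc $J'\subset J$ with nonempty interior. The divisor of a nonzero germ contains only finitely many of the annuli $\cA\times\{\la\}$, $\la\in J'$. Let $\Sigma$ be the infinite set of the roots of unity $\la\in J'$ for which this annulus lies neither in the polar set of $c$ nor in the zero set of $dc_1\wedge dc_2$. For $\la_0\in\Sigma$, let $\cA_0\subset\C^*$ be the largest annulus containing $\cA$ such that $c$ extends meromorphically to a neighborhood of $\cA_0\times\{\la_0\}$.

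\begin{lem}\label{boundary}
If $u_0\in\C^*$ is a boundary point of $\cA_0$, then $c$ does not extend meromorphically to a neighborhood of $(u_0,\la_0)$.
\end{lem}

\begin{proof}
Assume that it does, with $u_0$ on the outer circle (the other case is symmetric). Let $r_1$ be the radius of a circle in $\cA$. There are radii $r_1<R_1<|u_0|<R_2$, an open sector $V\ni u_0$ with vertex $0$ and a disc $\Delta$ centered at $\la_0$ such that $c$ is meromorphic on $(\cA_1\cup(\cA_2\cap V))\times\Delta$, where $\cA_i=\{r_1<|u|<R_i\}$.

Let $\la_1\in\Delta\cap J$, outside a finite set of roots of unity of small order. Then every ray lies in an open sector $V'$ such that $\la_1^{-i}V'\subset V$ and $\la_1^jV'\subset V$ for some $i,j\geq1$. By \eqref{convex}, $c$ is a rational function of $c\circ T^{-i}$ and $c\circ T^j$, which are meromorphic near $(\cA_2\cap V')\times\{\la_1\}$. The resulting extensions agree on overlaps, so $c$ extends near $\cA_2\times\{\la_1\}$. By Remark \ref{hartogs} it extends near $\cA_2\times\{\la_0\}$. This contradicts the maximality of $\cA_0$.
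\end{proof}

\begin{lem}\label{dichotomy}
Let $\la_0\in\Sigma$. Then $\cA_0=\C^*$, and one of the following holds:
\begin{itemize}
\item[(i)] the functions $c_i(\cdot,\la_0)$ are rational;
\item[(ii)] there are a disc $\Delta$ centered at $\la_0$ and a holomorphic function $q$ on $\Delta$, with $0<|q|<1$, such that $c$ extends meromorphically to $\C^*\times\Delta$ and $c(q(\la)u,\la)=c(u,\la)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $n$ be the order of $\la_0$. Set $u=e^x$ and $\la=\la_0e^{y/n}$, so that $T^n$ becomes $S$. The tuple $c$ is meromorphic near $\Pi\times\{0\}$, where $\Pi=\log\cA_0$ is a vertical strip, a half-plane or $\C$. It is $2\pi i$-periodic in $x$.

\emph{Step 1: an affine structure.} Choose $x_0\in\Pi$ such that $c$ is holomorphic and $(c_1,c_2)$ is a coordinate system at $(x_0,0)$. In these coordinates $c$ and $c\circ S$ are algebraic power series. By Remark \ref{etale} there are a smooth affine surface $X$, a germ of biholomorphism $H:(\C^2,(x_0,0))\to(X,P_0)$, a tuple $\tilde c$ of regular functions on $X$ and a morphism $\pi':X\to\C^2$ such that
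$$c=\tilde c\circ H,\qquad \pi'\circ H=\pi\circ H\circ S,\qquad\text{where }\pi=(\tilde c_1,\tilde c_2).$$
After shrinking $X$, both $\pi$ and $\pi'$ are \'etale, and the equations $\pi=\pi'$ define a reduced, smooth and connected algebraic curve $C\ni P_0$. Then $g=\pi^{-1}\circ\pi'$ is a well defined germ of biholomorphism along $C$. It fixes $C$ pointwise and satisfies $g\circ H=H\circ S$.

The Jacobian of $g$ on $C$ equals $1$ near $P_0$, hence everywhere. So, in local coordinates at any point of $C$ with $C=\{y=0\}$,
$$g=\big(x+a(x)y+O(y^2),\ y+b(x)y^2+O(y^3)\big),$$
and $a$ does not vanish because $C$ is reduced. In new coordinates $(h(x)+O(y),\ e(x)y+O(y^2))$, the map $g$ has the form \eqref{adapted} if and only if
$$ae'+be=0\qquad\text{and}\qquad ah'=e.$$
These equations are locally solvable, and they determine $h$ up to composition with an affine map. The functions $h$ thus form an affine atlas of $C$.

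Let $\phi$ be the germ at $P_0$ inverse to $H(\cdot,0)$. It is a chart of this atlas, so it continues along every path in $C$, with a monodromy group $\cH$ made of affine maps. By Lemma \ref{propagation}, $H$ continues along the image of the path under $\phi$, and so does $c=\tilde c\circ H$. By Lemma \ref{boundary} this image never reaches $\partial\Pi$. Therefore all the branches of $\phi$ take their values in $\Pi$, and
\begin{equation}\label{dev}
\psi\circ\phi=\tilde c|_C,\qquad\text{where }\psi=c(\cdot,0).
\end{equation}

\emph{Step 2: $\Pi=\C$.} Let $U$ be a small disc around $x_0$. For every $\alpha\in\cH$ we have $\alpha(U)\subset\Pi$, and $\psi\circ\alpha=\psi$ on the convex set $\Pi\cap\alpha^{-1}(\Pi)$. Assume that some $\alpha\in\cH$ has a derivative $\alpha'$ of modulus $>1$. If $\alpha'$ is not a positive real number, the sets $\alpha^m(U)$ do not all lie in one half-plane, so $\Pi=\C$. In all cases $\Pi\cap\alpha^{-m}(\Pi)$ is stable under the translation by $2\pi i/\alpha'^m$, which is therefore a period of $\psi$. This is impossible for large $m$, as $\psi$ is injective near $x_0$. So $\cH$ consists of isometries.

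Assume that $\Pi\neq\C$. The convex hull $\Pi'$ of the set of values of $\phi$ is a proper open convex subset of $\C$, invariant under $\cH$. The distance to $\partial\Pi'$ is concave on $\Pi'$. So $\operatorname{dist}(\phi,\partial\Pi')$ is a single-valued positive superharmonic function on $C$. It is not constant, since $\phi$ is open. But a compact Riemann surface with finitely many punctures carries no such function. Hence $\Pi=\C$.

\emph{Step 3: the alternative.} The group $\cH$ preserves the non-constant meromorphic map $\psi$, so it is discrete, and its group of translations $\Lambda$ has finite index. Thus $\phi$ induces a holomorphic map from a finite covering of $C$ to $\C/\Lambda$. Its fibers are finite by \eqref{dev}.

If $\Lambda$ has rank at most $1$, then $\C/\Lambda$ is $\C$ or $\C^*$, and this map is algebraic by Picard's theorem. By \eqref{dev}, $\psi$ is then rational on $\C/\Lambda$. Since $2\pi i$ is a period of $\psi$, the group $\Lambda$ is commensurable with $2\pi i\Z$, and (i) follows.

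If $\Lambda$ has rank $2$, choose $\omega_0\in\Lambda$ with negative real part. Along a corresponding loop, $H$ continues to a germ $H_1$ at $(x_0+\omega_0,0)$. The germ $\Theta=H_1^{-1}\circ H$ commutes with $S$, preserves $c$, and sends $(x,0)$ to $(x+\omega_0,0)$. A holomorphic germ $f$ invariant under $S$ depends only on $y$, because $f\circ S-f$ and $y\,\partial_xf$ have the same leading term in $y$. It follows that
$$\Theta(x,y)=\Big(\frac{\chi(y)}{y}\,x+\omega(y),\ \chi(y)\Big),\qquad\chi(y)=y+O(y^2),\quad\omega(0)=\omega_0.$$
So $c\circ\Theta=c$ holds near $\C\times\{0\}$. Together with the $2\pi i$-periodicity, this gives
$$c\big(x+2\pi i(y/\chi(y)-1),\,y\big)=c(x,y).$$
As $c$ is injective near $(x_0,0)$, we get $\chi(y)=y$. This is (ii), with $q=e^{\omega}$.
\end{proof}

In case (i) we have no bound on the degrees of the rational functions. We replace such a bound by a study of the ends of all these rational curves at once.

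\begin{lem}\label{ends}
Assume that {\rm(i)} holds for every $\la_0\in\Sigma$. Then $c$ extends meromorphically to $\PP^1\times\Delta$ for some disc $\Delta$ centered at a point of $\Sigma$.
\end{lem}

\begin{proof}
Fix a non-principal ultrafilter $\mathcal U$ on $\Sigma$. We say that a property holds for \emph{most} $\la$ if it holds on a set belonging to $\mathcal U$. We will prove that $c$ extends meromorphically near $(0,\la)$ for most $\la$. The change $(u,\la)\mapsto(1/u,1/\la)$ then gives the same near $(\infty,\la)$, and the lemma follows.

For $f\in E^*$, the function $f_\la=f(\cdot,\la)$ is a nonzero rational function for all but finitely many $\la\in\Sigma$. So
$$\nu(f)=(\ord_{u=0}f_\la)_\la\in\Z^\Sigma/\mathcal U$$
defines a valuation of $E$, trivial on $\C$. Since $(\si f)_\la(u)=f_\la(\la u)$, we have
\begin{equation}\label{inertia}
\nu(\si f)=\nu(f),\qquad\text{and}\qquad\nu(\si f-f)>0\ \text{ if }\nu(f)\geq0.
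\end{equation}
In particular $\nu$ is not trivial. Moreover, for every nonzero rational $2$-form $\omega\in\Omega^2_{E/\C}$,
\begin{equation}\label{jacobian}
\nu(\si\omega/\omega)=0.
\end{equation}
Indeed, write $\omega=j(u,\la)\,\frac{du}{u}\wedge d\la$. Then $f=\si\omega/\omega\in E$ equals $j(\la u,\la)/j(u,\la)$. So for most $\la$, of order $n$ say, the product of the $f_\la(\la^iu)$, $0\leq i<n$, is $1$. Hence $\ord_0f_\la=0$.

\emph{Step 1: a model on which $\si$ is \'etale.} Set $G=F\cdot\si F$ and $G'=G\cdot\si G$, and let $\cO$, $\cO'$ be their valuation rings. We claim that there are smooth affine surfaces $X$, $X'$ with function fields $G$, $G'$, such that $\nu\geq0$ on $\C[X']$ and the two embeddings $\mathrm{id},\si:G\to G'$ induce \'etale morphisms $\pi,\pi':X'\to X$.

The fields $G$ and $\si G$ are finite extensions of $\si F$ with the same value group. In residue characteristic zero, a finite extension of a strictly Henselian valued field is determined by its value group. So $G$, $\si G$ and $G'$ have the same strict Henselization. Thus $\cO'$ is local-\'etale over $\cO$ and over $\si\cO$, that is, a localization of an \'etale algebra \cite[Chapter X]{Ray}.

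If the residue field of $\cO$ is not $\C$, then $\nu$ is divisorial: $\cO$ and $\cO'$ are local rings of curves on smooth surfaces, and the claim follows.

Otherwise let $R_0\subset R_1\subset\cdots$ be the local rings of the centers of $\nu$ on the successive blow-ups of a smooth projective model of $G$. We use two facts about two-dimensional regular local rings \cite[Lemma 12 and Theorem 3]{Ab}. The union of such a sequence of quadratic transforms is the valuation ring. And if one such ring dominates another with the same fraction field, it is an iterated quadratic transform of it.

By the first fact, for large $n$, the ring $\cO'$ comes from a local-\'etale extension $R'_n$ of $R_n$ with fraction field $G'$, and also from such an extension $R''_n$ of $\si R_n$. Blowing up commutes with \'etale base change, so $(R'_n)$ and $(R''_n)$ are two sequences of quadratic transforms along $\nu$, each with union $\cO'$. By the second fact, $R'_n=R''_m$ for some $n$ and $m$. Let $\omega_i$ generate $\Omega^2_{R_i/\C}$. Then $\nu(\omega_n/\si\omega_m)=0$, so $\nu(\omega_n/\omega_m)=0$ by \eqref{jacobian}. But $\nu(\omega_i/\omega_{i+1})>0$ for all $i$, since the Jacobian of a blow-up vanishes on the exceptional curve. Hence $n=m$. So $R'_n$ is local-\'etale over $R_n$ and over $\si R_n$, and the claim follows again.

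\emph{Step 2: the center of $\nu$.} For most $\la$, the functions $f_\la$, for $f$ in a finite set of generators of $\C[X']$, define a germ $\psi'_\la:(\C,0)\to(X',P_\la)$. Set $\psi_\la=\pi\circ\psi'_\la$ and $g_\la=\pi'\circ\pi^{-1}$, where $\pi^{-1}$ is the branch through $P_\la$. Then $g_\la$ is a germ of biholomorphism fixing $\psi_\la(0)$, and
\begin{equation}\label{rotation}
g_\la(\psi_\la(u))=\psi_\la(\la u).
\end{equation}

The eigenvalues of $g_\la$ cannot be the same for most $\la$. Suppose they are, and let $n_0$ be the order of the torsion subgroup of the group they generate. The rotation $u\mapsto\la u$ acts with finite order on the image of $\psi_\la^*$ in $\C\{u\}/(u^i)$, for every $i$. By \eqref{rotation} its eigenvalues there are monomials in those of $g_\la$, so its $n_0$-th power acts trivially. Thus $\psi_\la(\la^{n_0}u)=\psi_\la(u)$ for infinitely many $\la$. This forces $\si^{n_0}$ to be the identity on $G$, which is absurd.

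Let $Y\subsetneq X'$ be the center of $\nu$. A function $f\in\C[X']$ vanishes at $P_\la$ for most $\la$ if and only if it vanishes on $Y$. By the previous paragraph $Y$ is not a point. So it is a curve, and for most $\la$ the point $P_\la$ lies on $Y$, outside any prescribed finite set. By \eqref{inertia}, $\pi=\pi'$ on $Y$. So $g_\la$ fixes pointwise the smooth curve germ $\pi(Y,P_\la)$, and its eigenvalues are $1$ and $\mu(P_\la)$, where $\mu$ is a regular function on $Y$. This function is not constant. Hence, for most $\la$, $d\mu(P_\la)\neq0$ and the image of $\psi'_\la$ is not contained in $Y$.

\emph{Step 3: extension.} Fix such a value $\la_0$, of order $n$, and drop the index. Take coordinates $(a,b)$ at $\psi(0)$ in which the fixed curve is $\{b=0\}$. Let $e\geq1$ be the order of $b\circ\psi$. Then $\mu(0)=\la_0^e$ by \eqref{rotation}. So $b\circ g^n/b-1$, which equals $\mu^n-1$ on $\{b=0\}$, has a simple zero on this curve, and we can take it as the coordinate $a$. The image of $\psi$ is fixed by $g^n$, so it is the curve $\{a=0\}$, and
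$$g^n(a,b)=\big(a+ab\,h(a,b),\ b(1+a)\big)$$
with $h$ holomorphic.

Let $\Psi$ be the meromorphic map to $X$ defined near $\C^*\times\{\la_0\}$ by $\C[X]\subset E$. Set $\la=\la_0e^{y/n}$. For a generic small $\delta>0$, the map $\Psi$ and its lift to $X'$ are holomorphic near $\{|u|=\delta,\ y=0\}$. There
$$\Psi(e^yu,y)=g^n(\Psi(u,y)),\qquad\Psi=\big(\alpha(u)y+O(y^2),\ \beta(u)+O(y)\big),$$
with $\beta=b\circ\psi$. The terms of order one in $y$ give $\alpha=u\beta'/\beta=e+O(u)$ and $h(0,\beta)=0$. So $a$ divides $h$.

Let $y<0$ be small and $|u|$ be close to $\delta$. Let $(a_j,b_j)$ be the orbit of $\Psi(u,y)$ under $g^n$. We have $|a_0/y-e|<\frac14$ if $\delta$ is small. As long as $|a_j/y-e|\leq\frac12$,
$$|b_{j+1}|\leq(1-|y|/4)\,|b_j|,\qquad|a_{j+1}-a_j|\leq Cy^2|b_j|,$$
where $C$ depends only on $g$ and $e$. Summing, we get $|a_{j+1}/y-a_0/y|\leq4C|b_0|$, which is less than $\frac14$ if $\delta$ is small. So the orbit stays in the chart. The formula $\Psi(e^{jy}u,y)=(g^n)^j(\Psi(u,y))$ then extends $\Psi(\cdot,y)$ to a bounded holomorphic map on $0<|u|\leq\delta$. Hence the Laurent coefficients of negative index of $(a,b)\circ\Psi$ vanish for small $y<0$, and therefore identically. So $\Psi$ is holomorphic near $(0,\la_0)$, and $c$ is meromorphic there.
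\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
By Lemmas \ref{dichotomy} and \ref{ends}, there is a disc $\Delta$ centered on $J$ such that $E$ lies in the field $\Omega$ of meromorphic functions on $\PP^1\times\Delta$, or on the family of elliptic curves $\C^*/q(\la)^\Z$, $\la\in\Delta$. The map $\si$ acts on $\Omega$, and $\Omega^\si$ is the field of meromorphic functions on $\Delta$. Moreover $\Omega$ is a function field in one variable over $\Omega^\si$. For $f\in E\setminus E^\si$, Remark \ref{disjoint} gives
$$[E:E^\si(f)]\leq[\Omega:\Omega^\si(f)]<\infty.$$
As $E$ has transcendence degree $2$, we get $E^\si\neq\C$. Also $E$ is generated over $E^\si$ by the $\si^jc$, $|j|\leq n$, for some $n$. Adjoin to these tuples the finitely many elements of $E^\si$ needed to express $\si^{\pm(n+1)}c$. They generate over $\C$ a field that contains $c$ and is stable under $\si^{\pm1}$, so this field is $E$.
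\end{proof}

\section{Euler surfaces}
In this section $\g$ is any non-exceptional invariant, $N=N_{\g,\e,s}$ and $\Gamma=\g+\e w^s$. We first recall the involutions of \cite{MW}. Let $\cM$ be the fraction field of the ring $\C\{z,\ovl z\}$ of germs of real analytic functions on $N$, and let $\K\subset\cM$ be the fraction field of $\C\{w\}$. Define $\kappa\in\C\{w\}$, and then $\la$, $\xi$, $\eta$, $t$, by
$$\kappa+\kappa^{-1}=\Gamma^{-1},\quad\la=\kappa^2,\quad z=\xi+\eta,\quad\ovl z=-(\kappa\xi+\kappa^{-1}\eta),\quad t=\xi\eta.$$
Then $\C\{z,\ovl z\}=\C\{\xi,\eta\}$, and the equation of $N$ reads $w=(4\Gamma-\Gamma^{-1})t$. The maps
$$\tau_1(\xi,\eta)=(\eta,\xi),\qquad\tau_2(\xi,\eta)=(\la^{-1}\eta,\la\xi),\qquad\si=\tau_1\circ\tau_2=(\la\xi,\la^{-1}\eta)$$
act on $\cM$ by composition. The holomorphic germs fixed by $\tau_1$ and $\tau_2$ form the rings $\C\{z,w\}$ and $\C\{\ovl z,w\}$. So complex conjugation exchanges $\tau_1$ and $\tau_2$. If $\g>\frac12$, then $\ovl\kappa=\kappa^{-1}$ and $\ovl\xi=-\kappa\xi$.

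\begin{rem}\label{constants}
The kernel of the derivation $D=\xi\partial_\xi-\eta\partial_\eta$ of $\cM$ is $\K$. So $\K$ is algebraically closed in $\cM$. Elements of $\cM$ that are linearly dependent over $\C$ on uncountably many small annuli $\{\xi\eta=t\}$ have zero Wronskian, so they are linearly dependent over $\K$.

Let $\mu\in\C\{t\}$, with $\mu(0)$ neither $0$ nor a root of unity. If $f\in\cM$ is invariant under $(\mu\xi,\mu^{-1}\eta)$, then $f\in\K$. Indeed, expand $f=\sum f_j(\xi)t^j$ in $\C((\xi))((t))$. The first non-constant $f_j$ would be invariant under $\xi\mapsto\mu(0)\xi$. So there is none, and $Df=0$. In particular the fixed field of $\si^n$ is $\K$ for every $n\geq1$.
\end{rem}

\begin{rem}\label{field}
Let $\Phi=(\phi_1,\phi_2)$ be a biholomorphism from $N$ onto an algebraic surface. We denote by $L_\Phi$ the algebraic closure of $\C(\phi_1,\phi_2)$ in $\cM$. It is stable under $\tau_1$. It contains $\ovl\phi_1$ and $\ovl\phi_2$ because $\Phi(N)$ is algebraic. So it is stable under conjugation, $\tau_2$ and $\si$. If $\Phi'$ is another germ of biholomorphism, then $\Phi'\circ\Phi^{-1}$ is algebraic if and only if the components of $\Phi'$ belong to $L_\Phi$.
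\end{rem}

For $q\in w\R\{w\}$ we set
$$Z_q=z\prod_{n\geq1}\Big((1-q^n)^2+\frac{q^nz^2}{t}\Big)^{(-1)^n}\in\R\{z,w\}.$$
We use the Jacobi functions with nome $q$, modulus $k$ and quarter period $K$ \cite[Chapters 21--22]{WW}. Write $\xi=\sqrt t\,e^{ix}$, $\kappa=e^{i\theta}$ and $h=2K\theta/\pi$. Then $z=2\sqrt t\cos x$ and $\ovl z=-2\sqrt t\cos(x+\theta)$. Jacobi's product formula gives
$$Z_q=C\sqrt t\,\cd(2Kx/\pi),\qquad\ovl Z_q=-C\sqrt t\,\cd(2Kx/\pi+h),$$
where $C=2\prod_{n\geq1}(1+q^n)^{2(-1)^n}$. If $q(t)\neq0$, then $Z_q$ and $DZ_q$ generate the field of meromorphic functions of $\xi\in\C^*/q(t)^\Z$. If $q=0$, they generate the rational functions of $\xi$.

Euler's addition theorem says that $X=\cd v$ and $Y=\cd(v+h)$ satisfy
$$X^2+Y^2-2\cn h\,\dn h\;XY=\sn^2h\;(1+k^2X^2Y^2).$$
Therefore
\begin{equation}\label{euler}
W_q=Z_q\ovl Z_q+A\,(Z_q^2+\ovl Z_q^2)+\frac{B}{W_q}\,Z_q^2\ovl Z_q^2,
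\end{equation}
where
$$A=\frac1{2\cn h\,\dn h},\qquad B=-k^2A^2\sn^4h,\qquad W_q=C^2tA\sn^2h=w+O(w^2).$$
Since $\cos\theta=1/(2\Gamma)$, the quantities $A$, $B$ and $\sn^2h$ are real analytic functions of $(\Gamma,q)$ near $(\g,0)$, with real values. Modulo $q^2$ we have $k^2=16q$, $2K/\pi=1+4q$ and $\sn h=\sin\theta\,(1+4q\cos^2\theta)$. Hence
\begin{equation}\label{expansion}
A=\Gamma(1+12q\sin^2\theta)+O(q^2),\qquad B=-16q\,\Gamma^2\sin^4\theta+O(q^2).
\end{equation}

For a unit $r\in\R\{w\}$, we call $\cJ_{q,r}=(rZ_q,r^2W_q)$ a \emph{Jacobi map}. It is a germ of biholomorphism. By \eqref{euler} it sends $N$ onto the surface $\cE_{a,b}$, where $a,b\in\R\{w\}$ (not necessarily algebraic) are given by
\begin{equation}\label{ab}
a(\varphi)=A(\Gamma,q),\qquad\varphi\,b(\varphi)=B(\Gamma,q),\qquad\varphi=r^2W_q.
\end{equation}

\begin{lem}\label{uniformization}
Every Euler surface with non-exceptional invariant is the image of its normal form by a Jacobi map $\cJ_{q,r}$. If $\e\neq0$, the series $q$ is unique.
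\end{lem}

\begin{proof}
By \eqref{expansion}, the map $(\Gamma,q)\mapsto(A,B)$ fixes $(\g,0)$ and is invertible there. So there are unique $\Gamma_1,q_1\in\R\{w\}$, with values $\g$ and $0$ at the origin, such that $(A,B)(\Gamma_1,q_1)=(a,wb)$. There is $\varphi\in w\R\{w\}$ with $\varphi'(0)>0$ such that $\Gamma_1\circ\varphi$ has the form $\g+\e w^s$, and $\varphi$ is unique if $\e\neq0$. Then \eqref{ab} holds exactly when $q=q_1\circ\varphi$ and $r^2=\varphi/W_q$.
\end{proof}

This series $q$ is the nome of the Euler surface.

\begin{proof}[Proof of Theorem \ref{classif}]
We first check that the only automorphisms of $N$ are $(\pm z,w)$, as in \cite{MW}. An automorphism induces an automorphism $\alpha$ of $\C\{\xi,\eta\}$ that commutes with $\tau_1$, $\tau_2$ and conjugation. So $\alpha$ preserves $\C\{t\}$, and $f=\alpha(\xi)$ satisfies $\si f=\alpha(\la)f$. Write $f=\sum_{n\in\Z}f_n(t)\xi^n$. If $f_n\neq0$, then $\la^n=\alpha(\la)$, and setting $t=0$ gives $n=1$. Thus $\alpha$ fixes $\la$, $\kappa$ and $\Gamma$, and it multiplies $\xi$, $\eta$, $z$, $\ovl z$ by $f_1$. So $f_1$ is real and $\alpha(w)=f_1^2w$. Since $\alpha(\Gamma)=\Gamma$, we get $f_1=\pm1$.

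Jacobi maps commute with $(-z,w)$. So, by Remark \ref{field}, two Euler surfaces are algebraically equivalent if and only if their Jacobi maps define the same field $L$. We compute this field for $\cJ_{q,r}$. It contains $A$ and $B$, because $a$ and $b$ are algebraic. The relations
$$\frac1{4A^2}=(1-\sn^2h)(1-k^2\sn^2h),\qquad-\frac B{A^2}=\sn^2h\cdot k^2\sn^2h$$
show that it contains $\sn^2h$ and $k^2$. So it contains
$$X_q:=\cd^2(2Kx/\pi)=A\sn^2h\;Z_q^2/W_q.$$
If $q=0$, then $L$ is the algebraic closure in $\cM$ of $\C(\Gamma,z^2/t)$. If $q\neq0$, it is that of $\C(k^2,X_q)$. In both cases $L=L_q$ depends only on $q$.

By the transformation theory of elliptic functions, $L_{q^n}=L_q$ for $n\geq1$. Conversely, assume that $L_q=L_{q'}$. Then $X_q$ and $X_{q'}$ are algebraically dependent over $\K$. So for each small $t\neq0$ they are algebraically dependent functions of $x$, and their groups of periods are commensurable. This means that $q(t)^m=q'(t)^n$ for some $m,n\geq1$. One pair $(m,n)$ serves for uncountably many $t$, so $q^m=q'^{\,n}$.

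Finally let $a=\g+\e w^s$ and $b=w^sp(w)$. In the proof of Lemma \ref{uniformization} we get $q_1=c_0w^{s+1}+\cdots$, with $c_0\neq0$ independent of $p$, and $\Gamma_1=a+O(w^{s+1})$. So the normal form is $N_{\g,\e,s}$, $\varphi=w+O(w^2)$ and $q=c_0w^{s+1}+\cdots$. For two such surfaces, $q^m=q'^{\,n}$ forces $q=q'$. Then \eqref{ab} shows that they have the same $\varphi$, and the same $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
The last assertion follows from the first and Theorem \ref{main}. Assume that $M$ is algebraically equivalent to an Euler surface. By Lemma \ref{uniformization} there is a biholomorphism $\Phi$ from $N$ onto $M$ whose field $L=L_\Phi$ is that of a Jacobi map $\cJ_{q,r}$. We have $\phi_2=P(\phi_1,\ovl\phi_1)$. So the integral closure $\mathcal B$ of $\C[\phi_1,\ovl\phi_1]$ in $L$ is also that of $\C[\phi_1,\phi_2]$. It is thus stable under conjugation and $\tau_1$, hence under $\si$.

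Assume that $q\neq0$, and set $\K_0=L\cap\K$. By \eqref{euler} and Remark \ref{disjoint}, $\K_0(rZ_q,r\ovl Z_q)$ is the function field of a curve of genus one over $\K_0$, on which $\si$ acts with infinite order. Consider the points of this curve that lie below a place of $L/\K_0$ where some element of $\mathcal B$ has a pole. They form a $\si$-stable set. These are the points below the poles of $\phi_1$ and $\ovl\phi_1$, so this set is finite and nonempty. But an automorphism of infinite order of a curve of genus one has no finite orbit.

Assume that $q=0$. Then $L$ contains $\xi$ and $\la$, and $\la$ is not constant. Let $\mathcal V$ be the set of valuations of $L$ that lie above a curve of the projective plane with affine coordinates $(\phi_1,\ovl\phi_1)$. By the assumption on $P$, the map $(\phi_1,\phi_2)$ extends to a finite morphism from this plane to the weighted projective plane $\PP(1,1,d)$. So $\mathcal V$ is also the set of valuations above the curves of $\PP(1,1,d)$. It is therefore stable under conjugation, $\tau_1$ and $\si$. Choose $v\in\mathcal V$ with $v(\la)>0$. The valuations $v\circ\si^n\in\mathcal V$ take the value $v(\la)$ on $\la$ and the value $v(\xi)+nv(\la)$ on $\xi$. So $\la$ vanishes on infinitely many curves of the normalization of the plane in $\C(\phi_1,\ovl\phi_1,\xi,\la)$, which is absurd.
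\end{proof}

\begin{rem}\label{generic}
The coefficient of $t$ in the multiplier $\la$ of the formal normal form is computed from the $3$-jets of the involutions. So, for fixed $\g$, the condition $s=1$ is the non-vanishing of a polynomial in the real and imaginary parts of the coefficients of degree $3$ and $4$ of $P$. By \eqref{expansion} it holds for $\cE_{\g,1}$. Thus Theorem \ref{poly} applies to generic polynomials of any degree $d\geq4$, and for example to
$$w=|z|^2+\g(z^2+\ovl z^2)+|z|^4+z^5+\ovl z^5$$
for every non-exceptional $\g$.
\end{rem}

\section{Proof of the main theorem}
If $M$ is algebraically equivalent to an Euler surface, it is biholomorphically equivalent to $N$ by Lemma \ref{uniformization}. Conversely, let $\Phi=(\phi_1,\phi_2)$ be a biholomorphism from $N$ onto $M$, and let $L=L_\Phi$. By Remark \ref{field}, we have to find a Jacobi map whose components are in $L$ and for which $a$ and $b$ are algebraic.

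\emph{Step 1: an algebraic first integral.} The functions $\phi_i$ are holomorphic on a small bidisc $\{|\xi|,|\eta|<\delta\}$. Since $\g>\frac12$, we have $|\la(t)|=1$ for real $t$. So $\si$ preserves the connected subset of this bidisc where $t$ is real, and all the $\si^n\phi_i$ are holomorphic near it. Since $\e\neq0$, the function $\la$ is a coordinate near some interval of small real values of $t$. There $\si$ is the map $T$ in the coordinates $(u,\la)=(\xi,\la)$. By analytic continuation, the $\si^n\phi_i$ satisfy the same algebraic relations there as at the origin.

So Theorem \ref{twist} gives a finitely generated field $E\subset L$, of transcendence degree $2$, with $\si E=E$ and $E^\si\neq\C$. The group generated by $\tau_1$ and conjugation contains $\langle\si\rangle$ as a normal subgroup of finite index. Replacing $E$ by the compositum of its images, we may assume that it is stable under this group.

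The field $\K_0=L\cap\K=L^\si$ has transcendence degree $1$ over $\C$ and is algebraically closed in $\cM$. It contains a series of positive order in $t$. Extracting a root, we see that it contains a series $t_0$ of order one. The field $E\K_0$ is the function field of a smooth projective curve $\cC_0$ over $\K_0$. By Remark \ref{disjoint}, $E\K$ is the function field of $\cC=\cC_0\otimes_{\K_0}\K$.

\emph{Step 2: the nome.} By Remark \ref{constants}, $\si$ is an automorphism of infinite order of $\cC$. So $\cC$ has genus $0$ or $1$, and it carries a nonzero regular vector field $\partial$ invariant under a power of $\si$. The two $\K$-derivations $D,\partial:E\K\to\cM$ are proportional. Their ratio is invariant under this power of $\si$, so it belongs to $\K$. Thus $D$ is itself a nonzero regular vector field on $\cC$.

For small $t\neq0$, the curve $\cC$ specializes to a holomorphic family of compact Riemann surfaces $\cC_t$ with nonzero vector fields. The inclusion $E\K\subset\cM$ gives non-constant holomorphic maps $p_t$ from the annuli $\{\xi\eta=t\}$ to $\cC_t$, which send $\xi\partial_\xi$ to these vector fields. Using the flow, we extend $p_t$ to all $\xi\in\C^*$.

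If the genus is $0$, then $p_t$ is a periodic orbit of a one-parameter group of homographies. So it is a homographic function of a power of $\xi$. In this case we set $q=0$.

If the genus is $1$, then $p_t$ identifies $\cC_t$ with $\C^*/\Lambda_t$ for a discrete subgroup $\Lambda_t$. The order $m$ of its torsion subgroup does not depend on $t$, and its $m$-th powers form an infinite cyclic group. Let $q(t)$ be the generator of modulus less than $1$ of this group. The function $q$ is holomorphic and bounded, so it extends to $t=0$, with $|q(0)|<1$. If $q(0)\neq0$, the elements of $E$ are invariant under the germ $(q\xi,q^{-1}\eta)$, and $E\subset\K$ by Remark \ref{constants}. This is absurd, so $q(0)=0$. Since $E$ is stable under conjugation and $\ovl\xi=-\kappa\xi$, we have $\Lambda_{\ovl t}=\ovl{\Lambda_t}$. Hence $q\in w\R\{w\}$.

Set $Z=Z_q$. In both cases, any $f\in E$ is a rational function of $Z$ and $DZ$ on each small annulus. By Remark \ref{constants} there is a nontrivial linear relation over $\K$ between finitely many of the $fZ^i$, $Z^i$ and $Z^iDZ$. It involves $f$, because $Z$ is transcendental over $\K$ and $\tau_1$ fixes $Z$ and changes the sign of $DZ$. So $E\subset\K(Z,DZ)$.

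\emph{Step 3: there is a unit $r\in\C\{w\}$ with $rZ\in L$.} Let $\K^a$ be the algebraic closure of $\K$, which is the field of convergent Puiseux series in $t_0$. Let $\K_0^a\subset\K^a$ be that of $\K_0$. We work in the field $\cM\otimes_\K\K^a$. Let $\cT$ be the curve with function field $\K^a(Z,DZ)$, and let $p:\cT\to\cC\otimes\K^a$ be the covering given by Step 2. Let $O\in\cT$ be the point $\xi=\sqrt t$. The point $p(O)$ is fixed by $\tau_1$, which acts nontrivially on $\cC_0$ since it conjugates $\si$ to $\si^{-1}$. So $p(O)$ is defined over $\K_0^a$.

In genus $0$, the two fixed points $p(0)$, $p(\infty)$ of $\si$ are defined over $\K_0^a$ as well. So is the coordinate that takes the values $0$, $\infty$, $1$ at $p(0)$, $p(\infty)$, $p(O)$. This coordinate is a power of $\xi/\sqrt t$. Hence $Z/\sqrt t=\xi/\sqrt t+\sqrt t/\xi$ is algebraic over $L$.

In genus $1$, $p$ is an isogeny for the origins $O$ and $p(O)$. The isogenies onto an elliptic curve defined over $\K_0^a$ are defined over $\K_0^a$, and so are the torsion points of their sources. The zeros and poles of $\cd$ are torsion points. So the divisor of $Z$ is defined over $\K_0^a$.

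In both cases there is a nonzero $r\in\K^a$ such that $rZ$ is algebraic over $L$. Multiplying by a rational power of $t_0$, we may assume that $r$ has order $0$. The conjugates $r'$ of $r$ over $\K$ have the same constant term, and each $r'Z$ is algebraic over $L$. We replace $r$ by their sum. Then $r$ is a unit of $\C\{w\}$, and $rZ\in L$.

\emph{Step 4: conclusion.} The elements $1$, $Z^2$, $\ovl Z^2$, $Z^2\ovl Z^2$ are linearly independent over $\K$. Otherwise $\ovl Z^2$ would lie in $\K(Z^2)$; it would be fixed by $\tau_1$ and $\tau_2$, and so lie in $\K$. Set $Z'=rZ$. Equation \eqref{euler} reads
$$Z'\ovl{Z'}=r\ovl rW_q-A\frac{\ovl r}{r}\,Z'^2-A\frac{r}{\ovl r}\,\ovl{Z'}^2-\frac{B}{r\ovl rW_q}\,Z'^2\ovl{Z'}^2.$$
Both $Z'$ and $\ovl{Z'}$ are in $L$. So the four coefficients on the right are in $\K_0$, by Remark \ref{disjoint}. In particular $(\ovl r/r)^2\in\K_0$, hence $\sqrt{r\ovl r}/r\in\K_0$. We may thus replace $r$ by the real unit $\sqrt{r\ovl r}$.

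Now $rZ_q\in L$, and $r^2W_q$, $A$, $B$ belong to $\K_0$. So $\cJ_{q,r}\circ\Phi^{-1}$ is an algebraic biholomorphism from $M$ onto $\cE_{a,b}$. Since $\K_0$ has transcendence degree $1$, the series $a$ and $b$ defined by \eqref{ab} are algebraic. This proves Theorem \ref{main}.\qed

\begin{rem}\label{sharp}
Theorem \ref{main} is false for $\g<\frac12$, by Theorem \ref{poly} and the convergence theorem of \cite{MW}. It is also false for $\e=0$. On the quadric with $\g=2$, which is non-exceptional, we have $(\ovl z+z/4)^2=w/2-15z^2/16$. So
$$\Phi=\big(e^z-1,\ \cosh(\ovl z+z/4)-1\big)$$
is the restriction of a biholomorphism. Its components and their conjugates are algebraic over $\C(e^z,e^{\ovl z})$, so its image is an algebraic surface. If this surface were algebraically equivalent to an Euler surface, $L_\Phi$ would contain a nonzero element of $t\C\{t\}$. This element vanishes on the line $\eta=0$, so $e^\xi$ and $e^{-\kappa\xi}$ would be algebraically dependent. This is false, since $\kappa\notin\Q$.
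\end{rem}

\end{document}
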